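# Stationary States and Time Averages for Hard Balls with Thermal Walls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ hard balls in a smooth, positively curved, semi-algebraic container of dimension $d\ge2$, such as a ball or an ellipsoid. The wall re-emits each ball with a Maxwellian velocity at the local temperature, which may vary arbitrarily between two positive bounds. We prove that this gas has a unique stationary state. It is equivalent to Lebesgue measure, gives the time averages of almost every random orbit, and attracts the law of the process in total variation. The two hypotheses, stated in Section 2.2, concern only the configuration space. They allow arbitrarily large $N$ and every volume fraction below that of the cubic lattice.

*Key-words:* hard balls, non-equilibrium stationary states, thermal walls, time averages.

**Résumé.** Un gaz de sphères dures, enfermé dans un récipient strictement convexe dont la paroi a une température non uniforme, possède un unique état stationnaire sous deux hypothèses géométriques. Cet état est équivalent à la mesure de Lebesgue et décrit les moyennes temporelles.

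## 1. Introduction

Goldstein, Lebowitz and Presutti [GLP] and Goldstein, Kipnis and Ianiro [GKI] constructed the stationary state of finitely many Newtonian particles in a vessel whose wall has non-uniform temperature. Their particles repel each other through smooth forces of long range, so a particle randomized at the wall is felt at once by all the others. The existence of such a state is the first step in the program towards Fourier's law described in [BLR]. It was later obtained for networks of oscillators [EPR, CEHR], and for thermostatted billiards whose particles do not collide with each other [CF, KY].

For hard balls, the basic model of kinetic theory, the question has to our knowledge remained open. In a dense gas the noise reaches most balls only through long chains of collisions. Moreover, no invariant measure is known in advance. The theory of [SC, S2] describes Lebesgue almost every orbit, and so cannot prevent time averages from concentrating on a singular set, for instance on orbits with multiple collisions. Even a bound on the energy needs an argument.

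We prove (Theorem 1) that *a gas of hard balls which cannot jam, and in which any two balls can trade places, has exactly one stationary state for every wall temperature profile*. Neither the density nor the temperature difference is assumed small. At constant temperature this gives convergence to the Gibbs state. By comparison, ergodicity in a box with specular walls is, as far as we know, available only for two balls [S1].

The strategy is Araújo's [A]. To handle noise acting in too few directions, he passes to limit points, whose orbits can be followed under *every* perturbation, and works with minimal invariant domains. On limit points the itinerary does not depend on the perturbation. The dynamics then turns the noise directions until the map from perturbations to states is a submersion. We follow this plan, measuring minimality by dimension. The new step is to emit one ball so fast that the others appear frozen. Minimality then forces the attainable velocities to form linear spaces, and this is incompatible with the curvature of the balls unless every ball that is hit is completely randomized.

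We also use the monotone quadratic form of dispersing billiards [SC, LW] and limit theorems for semi-algebraic families [MS, vdD]. Lemma 5.1 extends collision bounds of [I, BFK] to a wall that injects energy.

Sections 2 and 3 contain the statements, and Section 4 outlines the proof, which occupies Sections 5 through 8. Section 9 lists some questions.

## 2. Setting, Definitions and the Main Theorem

### 2.1 The Gas

Let $\Lambda\subset\mathbb R^d$, $d\ge2$, be a bounded open convex semi-algebraic set whose boundary is $C^\infty$ with positive principal curvatures. It is the region available to the centers of the balls. We write $\nu(z)$ for the inward unit normal. There are $N\ge2$ balls of unit mass and diameter $\sigma$, where $\sigma$ is smaller than all principal radii of curvature of $\partial\Lambda$. Two standard facts follow.

- **(G1)** We have $(y-z)\cdot\nu(z)\ge c|y-z|^2$ for $z\in\partial\Lambda$ and $y\in\overline\Lambda$. Thus a collision pushes a ball on the wall outwards, at a definite angle to the wall.
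- **(G2)** The map $z\mapsto z+\sigma\nu(z)$ is a diffeomorphism onto a strictly convex hypersurface $\partial_\sigma\Lambda$. A sphere of radius $\sigma$ centered on $\partial_\sigma\Lambda$ is inscribed in $\overline\Lambda$. Any other such sphere centered in $\overline\Lambda$ is transversal to the wall.

Fix a connected component $\mathcal Q$ of $\{q\in\Lambda^N:|q_i-q_j|>\sigma\text{ for }i\ne j\}$, and a measurable function $T:\partial\Lambda\to[T_0,T_1]\subset(0,\infty)$. The balls move in straight lines and collide elastically. When a center reaches $z\in\partial\Lambda$, that ball is *launched* with a new velocity $u$, drawn with density proportional to
$$(u\cdot\nu(z))_+\,e^{-|u|^2/2T(z)}.$$

A piece of trajectory is *regular* if its contacts, between balls or with the wall, occur one at a time and with nonzero normal velocity. A point $(q,v)$ with $v\neq0$ is *regular* if almost surely its trajectory is regular up to each wall hit. Lebesgue almost every point is regular. For constant $T$ this is the usual consequence of the invariance of the Gibbs flux measure, and changing $T$ does not change null sets.

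### 2.2 Statement of the Result

The *constraints* are the functions $|q_i-q_j|-\sigma$ and $\operatorname{dist}(q_k,\partial\Lambda)$. We denote them by $g_\alpha$ and their unit gradients by $n_\alpha$. A constraint is *active* where it vanishes.

**Theorem 1.** *Suppose that*

*A) for every $q\in\overline{\mathcal Q}$ there is $X\in\mathbb R^{Nd}$ with $X\cdot n_\alpha>0$ for all constraints active at $q$;*

*B) $\mathcal Q$ is invariant under relabeling the balls.*

*Then there is a stationary probability $\mu$ on $\mathcal Q\times\mathbb R^{Nd}$, equivalent to Lebesgue measure, such that for every regular initial point:*

1. *the process $x(t)$ is almost surely defined for all $t\ge0$;*
2. *$\frac1t\int_0^t\varphi(x(s))\,ds\to\int\varphi\,d\mu$ almost surely, for each bounded measurable $\varphi$;*
3. *the law of $x(t)$ converges to $\mu$ in total variation.*

*In particular, $\mu$ is the only stationary probability carried by the regular points.*

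**Example 1.** Given $\Lambda$ and $N$, hypothesis A) fails for only finitely many $\sigma$ (compare [BBK]). Indeed, failure means that $\sum\lambda_\alpha\nabla g_\alpha=0$ for some active constraints and some $\lambda_\alpha\ge0$, not all zero. This is a semi-algebraic condition on $\sigma$. If it held on an interval, we could choose a $C^1$ curve $q(\sigma)$ with a fixed active set. Pairing with $q'(\sigma)$ shows that the multipliers of the ball–ball constraints vanish. The wall normals are linearly independent, a contradiction.

**Example 2.** Take a face-connected union of at least two cubes of a grid of mesh greater than $\sigma$, contained in $\Lambda$ and having at least $N+2$ vertices. Balls placed on vertices can slide along edges to vacant vertices. On a 2-connected graph other than a cycle, with two vacancies, such moves realize every permutation [KMS]. So the component containing these configurations satisfies B). As $\sigma\to0$ this covers every volume fraction below $\pi/4$ for $d=2$, and below $\pi/6$ for $d=3$.

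## 3. Invariant Families

Limits of regular trajectories need not be regular, so we enlarge the dynamics. A *path* is a piecewise straight motion in $\overline{\mathcal Q}$ with a finite ordered list of events, several of which may occur at one instant. There are two kinds of events.

- A *collision* replaces $v$ by $v+\lambda n_\alpha$, where $\alpha$ is an active ball–ball constraint and $\lambda=-2n_\alpha\cdot v>0$.
- A *wall event* erases the velocity of a ball $k$ with $q_k\in\partial\Lambda$ and $v_k\cdot\nu\le0$. The ball is then launched with a velocity $u$ such that $u\cdot\nu>0$.

A ball resting on the wall may thus have a wall event at any time. A *burst* is a sequence of collisions at one instant. A ball is *isolated* if it touches no other ball.

A *wall state* is a triple $(k,q,v)$ with $q\in\overline{\mathcal Q}$, $q_k\in\partial\Lambda$ and $v_k=0$. We call $k$ its *marked* ball. A state is *frozen* if $v=0$. A *step* is a path that starts by launching the marked ball and ends with the next wall event.

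By Lemma 5.1(a) below, steps have bounded length and boundedly many collisions. Hence they form a semi-algebraic set. Moreover, steps whose initial states and launch velocities converge, with $u\cdot\nu>0$ in the limit, subconverge to a step.

**Definition 3.1.** An *invariant family* is an increasing union $Y=\bigcup Y_n$ of nonempty closed semi-algebraic sets of wall states such that:

- each $Y_n$ is invariant under $v\mapsto sv$ for $s\ge0$;
- for every $y\in Y_n$ and every launch velocity, some step with these data ends in $Y_{n+1}$.

This plays the role of the completely invariant sets of [A].

**Theorem 2.** *Under A) and B), every invariant family has nonempty interior.*

**Conventions.** All families of paths below depend semi-algebraically on parameters in an open set, and the parameters include the launch velocities. Choices of steps are made semi-algebraically. Off a nowhere dense set such a family is analytic, and its itinerary and ranks are locally constant [BCR]. A *piece* is its restriction to a small connected open set of such parameters. *Generic* means outside a semi-algebraic set of lower dimension. We often use that $\dim(\overline Z\setminus Z)<\dim Z$ for semi-algebraic $Z$.

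A *sheet* $S$ is the manifold of states $(q,v)$ swept out by a piece between two consecutive instants with events. Its *position rank* is the generic rank of the map from parameters and time to $q$. Ball $k$ is *free* in $S$ if $S$ is locally invariant under arbitrary changes of $(q_k,v_k)$. It is *position-free* if the set of positions is locally invariant under arbitrary changes of $q_k$. We call $S$ *linear* if its fibers over positions are open subsets of linear subspaces $V(q)$.

## 4. An Outline of the Proof

1. A free ball can hit only free balls, provided the sheets before and after the collision are linear and have equal position rank (Section 5).
2. A ball making very short flights along the wall imitates a fixed obstacle, the *anchor*. It also lets us freeze the gas at any moment.
3. For the anchored gas, families of minimal dimension are linear. By item 1 and hypothesis B), all balls become free (Section 6).
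4. Every invariant family contains the trajectories of an anchored gas. This gives Theorem 2 (Section 7).
5. Theorem 2 yields a minorization that is uniform on bounded energies. With an energy estimate, it gives Theorem 1 (Section 8).

## 5. Basic Lemmas

### 5.1 Counting Events

Call a launch *elastic* if it lies within distance $\eta$ of $w+(2|w\cdot\nu|+1)\nu$, where $w$ is the velocity just erased. For the first launch of a path we take $w=0$.

**Lemma 5.1.** *(a) Paths without wall events have uniformly bounded length and number of collisions. This remains true if one ball is held fixed and reflects the others specularly.*

*(b) Under A) there is $\eta>0$ with the following property. Given $K_1,K_2,\dots$, there are $n_0$ and $H_*$ such that, in any $n_0$ steps with elastic launches and initial energy $|v|^2\ge H_*$, for some $j$ the $j$-th step ends with an arrival speed greater than $K_j$.*

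**Proof.** Put the origin at the fixed ball, if there is one. Then $q\cdot v=O(|v|)$ grows at rate $|v|^2$ and jumps upwards at collisions. This bounds the length in (a).

Suppose the rest of (a), or (b), fails. We get a sequence of paths with more and more events. In case (b) their energies tend to infinity and their arrival speeds are at most $K_j$. Wall events among the first $i$ events then change $q\cdot v$ and $|v|^2$ by bounded amounts. So in the limit the length up to the $i$-th event is bounded independently of $i$.

Each event changes $v$ by $\lambda(n_\alpha+\zeta)$, where
$$\lambda>0,\qquad|\zeta|\le\eta,\qquad|n_\alpha\cdot\bar v|\le\kappa ,$$
and $\bar v$ is the mean of the velocities before and after. Here $\kappa=0$ in (a) and $\kappa=1$ in (b). At wall events $\lambda\ge1$.

By diagonal extraction, the type of the $i$-th event stabilizes, and its position and the length traveled before it converge. Fix a small $\rho$. After discarding finitely many events, every remaining type recurs infinitely often and the remaining length is less than $\rho$. There is then a unit vector $X$ with $X\cdot n_\alpha\ge3c$ at all remaining events, for a uniform $c>0$. In (a) take the dilation, and in (b) use A) and compactness. Let $\eta<c$.

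Consider $M$ consecutive blocks of events, each containing every remaining type. Let $I=\sum\lambda$ over these blocks. Choose a block whose sum is at most $I/M$, and a velocity $v^*$ attained in it. Since $X\cdot v$ increases by at least $2cI$, the first or the last velocity is at distance at least $cI$ from $v^*$. On the other hand, each event changes $|v-v^*|^2$ by
$$-2\lambda\,n_\alpha\cdot v^*+O\big(\lambda(\kappa+\eta I)\big).\tag{1}$$

Within the chosen block, $|n_\alpha\cdot v^*|\le\kappa+2I/M$. For a pair of balls, $n_\alpha\cdot v^*$ is a fixed positive multiple of $(q_i-q_j)\cdot(v_i^*-v_j^*)$, whose time derivative is at least $-C|v|\,|v-v^*|$. Therefore
$$n_\alpha\cdot v^*\ge-\kappa-2I/M-C\rho I$$
at later events, and the opposite bound holds at earlier ones.

For a wall constraint, the ball concerned has speed at most $K+2I$, where $K$ bounds the arrival speeds in the $M$ blocks. The duration of the blocks tends to $0$. So $n_\alpha\cdot v^*$ varies by at most $C\rho I+o(1)(1+I)$.

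Summing (1) forwards or backwards from $v^*$ gives
$$c^2I^2\le CI\big(\kappa+(\eta+\rho+1/M)I+o(1)(\kappa+I)\big).$$
For small $\eta,\rho$ and large $M$ we obtain $I\le C'\kappa$, with $C'$ independent of $M$. In (a) this contradicts $I>0$. In (b), wall events recur by (a), so $I\ge M$. This is impossible for $M>C'$. ∎

### 5.2 Fronts

A variation of the parameters gives, at fixed time, a vector $(\delta q,\delta v)$. Put $Q=\delta q\cdot\delta v$. During flight, $\dot Q=|\delta v|^2$.

At a collision of $i$ and $j$ at time $\tau$, the vector $e=\delta q^\pm+v^\pm\delta\tau$ is orthogonal to $n_\alpha$. Differentiating $v^+=v^-+\lambda n_\alpha$ and using conservation of energy, we get
$$\delta q^+=R\,\delta q^-,\qquad Q^+-Q^-=\frac{\lambda}{\sigma\sqrt2}\,|e_i-e_j|^2\ge0,\tag{2}$$
where $R$ is the reflection in $n_\alpha^\perp$. If $\delta q^-=0$ then $\delta v^+=R\,\delta v^-$, so variations are transformed injectively. The same monotonicity holds at a reflection on a fixed ball, for variations that do not move that ball.

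A *front* is a linear space $L$ of variations on which $Q\ge0$.

**Lemma 5.2.** *Flights and collisions carry fronts to fronts of the same dimension. After a flight of positive duration, $\delta q$ is injective on a front until the next launch. After a launch there is a front of at least the previous dimension. Launching from a manifold of frozen wall states of dimension $m$ produces a front of dimension $m+1$.*

**Proof.** The first claim follows from (2). If $\delta q(t)=0$, then $Q(t-s)=-s|\delta v|^2$, which gives the second.

At the first launch after a flight, keep the variations that fix its time and its place on the wall. These are at most $d$ conditions. Erasing $\delta v_k$ does not change $Q$ on them, and loses no dimension because $\delta q$ is injective. Then add the $d$ variations of the launch velocity.

At a further launch at the same instant, or at a launch from a frozen state, the time is already fixed. Keep the variations with $\delta q_k=0$ and make $\delta v_k$ arbitrary. The dimension changes by $d-a-b$, where $a$ is the rank of $\delta q_k$ on $L$, and $b$ is the dimension of the subspace of $L$ where only $\delta v_k$ is nonzero. Since $Q\ge0$, this subspace is orthogonal to $\delta q_k(L)$, so $a+b\le d$. For the tangent space of a frozen manifold, $b=0$ and $a\le d-1$. ∎

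**Remark 5.1.** Suppose that at a time $\tau$, depending on the parameters, $\delta q$ fills the tangent space of a manifold $P$ containing the positions. Suppose also that the points $q(\tau)$ lie in a hypersurface $H\subset P$. Since $\delta q=e-v\,\delta\tau$ with $e\in TH$, these points fill an open subset of $H$, and $v$ is transversal to $H$.

### 5.3 Collisions with a Free Ball

**Lemma 5.3.** *Let the sheets $S^-$ and $S^+$ be separated by a burst involving a ball $k$ that is free in $S^-$. Suppose the position rank of $S^+$ does not exceed that of $S^-$. Then generically the burst is a single collision of $k$ with a ball $j$, which touches no third ball and is position-free in $S^-$. If both sheets are linear, then $j$ is free in $S^-$.*

**Proof.** Since $k$ is free, generically it touches only one ball $j$, and does so when the other balls are in a generic state. Any contact among those balls then holds identically on $S^-$. Let $n$ be the unit vector from $q_k$ to $q_j$. It varies in an open set while the other balls stay fixed.

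Let $P^-$ be the manifold of positions of $S^-$, and $H\subset P^-$ the contact hypersurface. Let $R(q)$ be the product of the reflections in the burst. By (2) and the constant rank theorem, the positions of $S^+$ extend across $H$ to an analytic manifold $P^+$, and $TP^+=R\,TP^-$ along $H$.

Fix $q\in H$. The line $q+tR(q)v$ lies locally in $P^+$ for an open set of $v_k$, the other velocities being fixed. Expand the equations of $P^+$ in powers of $t$, and take the terms of top degree in $v_k$. We find that the same holds when $v_k$ is arbitrary and all other velocities vanish. If also $v_k\perp n$, then $Rv=v$. These tangent lines fill an open subset of $P^-$ next to $H$. Hence $P^+=P^-$ near $q$.

In particular, the permanent contacts survive the burst. So the connected cluster $K$ of balls in permanent contact that contains $j$ moves by translation both before and after. Let $\bar q$ be its center of mass, and $Jn$, with $J>0$, the impulse it receives from $k$. Then
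$$0=\sum_{l\in K}(q_l-\bar q)\otimes\Delta v_l=J(q_j-\bar q)\otimes n+\sum c_{ll'}\,(q_l-q_{l'})^{\otimes2},$$
where the $c_{ll'}\ge0$ describe the internal impulses. The first term on the right is thus symmetric for an open set of $n$. This forces $q_j=\bar q$, and then all $c_{ll'}=0$. Every ball of $K$ changes velocity, so $K=\{j\}$.

Write $n^{(k)}$ for the vector with $n$ in the $k$-th place and zeros elsewhere. Now $R$ exchanges $n^{(k)}$ and $n^{(j)}$, and it preserves $TP^-$. Thus $n^{(j)}\in TP^-$. Varying $n$ shows that $j$ is position-free.

Suppose both sheets are linear. Their fibers extend analytically across $H$, where $V^+=RV^-$. The relation $v\in V^+(q+tv)$ holds for an open set of $v\in V^+(q)$, hence for all of them. Apply it to the tangent lines above. At a point just outside $H$, it shows that $V^+$ contains every velocity of $k$ directed along a tangent to the sphere of radius $\sigma$ about $q_j$. These directions span $\mathbb R^d$.

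By continuity $n^{(k)}\in V^+$ on $H$, so $n^{(j)}\in V^-$. Varying $n$, we see that $S^-$ is invariant under changes of $v_j$. It is also invariant under free flight, and hence under changes of $q_j$. ∎

### 5.4 Maneuvers along the Wall

Let $b$ be an isolated marked ball. A nearly tangential launch makes it fly along a short chord, whose endpoint and duration can be prescribed independently. Each maneuver below uses open sets of launch velocities, and a number of steps that stays bounded as the accuracy increases.

- **(M1) Waiting and sliding.** A slow, short chord lets a prescribed time pass, provided no ball comes to touch the position of $b$. In the limit $b$ stays fixed. Fast chords slide $b$ along the wall.

- **(M2) Reflecting.** Suppose an isolated ball $j$ is about to hit $b$ transversally, and $n=(q_j-q_b)/\sigma\ne\nu$. Just before the impact, launch $b$ almost tangentially with $u\cdot n$ close to $-v_j\cdot n$. In the limit $j$ is reflected specularly, and by (G1) $b$ lands at once.

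- **(M3) Exchanging.** Suppose an isolated ball $k$ reaches the wall while $b$ waits. We may launch $k$ arbitrarily and let $b$ land just afterwards. Or we may let $k$ wait and launch $b$ arbitrarily.

- **(M4) Tapping.** Suppose the region where $b$ can slide is partly bounded by spheres of radius $\sigma$ about other centers, transversal to the wall. Consider a generic point of this boundary. The spheres through it cut the wall along the same hypersurface and, by (G1), at different angles. So near this point $b$ moves in a wedge between the wall and a single ball $j$. Launch $b$ fast into the wedge, so that it hits $j$ at an arbitrarily small distance from the wall. By (G1), after the burst it lands before any other event.

## 6. The Anchored Gas

Only hypothesis B) is used in this section.

A *gate* is a state in which two isolated balls lie on the wall with erased velocities, no other moving ball is on the wall, and no pair in contact is approaching. A *move* chooses one of the two balls as *anchor* and launches the other. The anchor is held fixed and reflects specularly. The move ends when a moving ball arrives at the wall.

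A move is *simple* if it ends in a gate, formed by that ball and the anchor, and at each instant at most one of the following occurs: a burst among balls off the wall, one reflection on the anchor, or the arrival. Regular moves are defined as before.

**Definition 6.1.** A *scheme* starts from a parameterized family of frozen gates of the form $C\times U\times U'$, where $U,U'$ are open in $\partial\Lambda$ and $C$ describes the other balls. Write $m-1$ for its dimension. To each finite sequence of choices of anchor and generic launch velocities, the scheme assigns a sequence of simple moves, semi-algebraically and compatibly with truncation. All its sheets are required to have position rank at most $m$.

**Proposition 6.1.** *Every scheme reaches an open set of gates.*

**Proposition 6.2.** *The gates reached by regular moves from a nonempty open set of gates are dense.*

We prove both by induction on $N$. The first uses the second for fewer balls, and the second uses the first for $N$ balls.

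### 6.1 Ranks

Put $p=m-d+1$.

**Property 6.1.** *Along a scheme, the position of the anchor has rank $d-1$, and there is a front of dimension $p$ fixing the anchor. Hence $\delta q$ has rank $m$ at every time after a launch.*

This holds after the first launch. At the arrival of a ball $k$, the map $\delta q_k$ sends the front onto $\mathbb R^d$. Otherwise relaunching $k$ would give a larger front, and a position rank above $m$. So the arrival point has rank $d-1$, and the construction of Lemma 5.2 continues with either choice of anchor.

A family of gates of dimension $g$ produces sheets of dimension $g+d+1$, and the next arrival removes at most $d+1$ dimensions. So dimensions never decrease along a scheme. Let $g$ now be the largest dimension of its families of gates. Call a piece of gates *saturated* if it has this dimension. All pieces following a saturated one are saturated.

Let $G$ be saturated, and send one gate ball along a short chord. This makes its position arbitrary and lets the other balls fly for an arbitrary short time, yet it cannot increase the dimension. Therefore, locally,
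$$G=G'\times U\times U',\tag{3}$$
where $G'$ is a manifold of states of the other $N-2$ balls, invariant under free flight. By counting dimensions, the sheets next to such a gate, on moves between saturated gates, have the form $G'\times(\text{anchor position})\times(\text{one free ball})$.

### 6.2 Freezing

**Lemma 6.3.** *Let $(q(w),v(w))$ be a saturated piece. Continue it with launch velocities $u_i/\varepsilon$ and rescale time, so that it starts from $(q,\varepsilon v)$ with launch velocities $u_i$. As $\varepsilon\to0$, these trajectories converge for generic $(w,u)$. The limits form a scheme that commutes with rescaling all velocities. Near a generic $(w,u)$, the final gate is $\Psi(q,\varepsilon v,u)$ for a map $\Psi$ analytic near $(q,0,u)$.*

**Proof.** By semi-algebraicity we may assume that the itinerary is constant for small $\varepsilon$ and for $(w,u)$ in a piece. We argue by induction on the instants with events. Suppose that up to time $\tau$ the trajectory is analytic in $(q,\varepsilon v,u)$ at $\varepsilon=0$. Suppose also that the positions at each of these instants fill the same manifold for $\varepsilon=0$ as for $\varepsilon>0$.

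Let $g_\alpha$ be the constraint causing the next event, and $\tau'$ the limit of its time. The same constraints are active at $\tau$ for $\varepsilon=0$ and for $\varepsilon>0$. None of them can cause the next event, except that of a ball just launched, whose chord has positive length in the limit. Hence $\tau'>\tau$.

Extend the straight motion to all times. The map $(w,u,\varepsilon,t)\mapsto q$ is analytic and has rank at most $m$. At $\varepsilon=0$ and $t=\tau'$ it has rank $m$ without varying $\varepsilon$. Indeed, the limit family has a front of dimension $p$ by Lemma 5.2, and its anchor has rank $d-1$ by (3). So locally all these positions lie in one manifold $P$ of dimension $m$, which the limit family fills.

The function $g_\alpha$ is not identically zero on $P$. It vanishes on the limit event positions, which have dimension at least $m-1$. Near a generic one, its zero set is therefore a smooth hypersurface $H$. The event positions for $\varepsilon>0$ lie in $H$, and $dg_\alpha|_P\ne0$ there. Hence $dg_\alpha|_P\neq0$ generically on $H$. By Remark 5.1, $\nabla g_\alpha\cdot v\ne0$ in the limit.

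The event time is thus given by the implicit function theorem. Define $\Psi$ across the event by applying, at that time, the product of reflections or the erasure prescribed by the itinerary. This completes the induction.

The limit moves are simple, once collisions of zero impulse are dropped. Rescaling $u$ only reparameterizes $\varepsilon$, which gives the homogeneity. ∎

Ranks do not increase in a limit, so freezing does not increase $g$. Call a scheme *minimal* if its $g$ is the least among all schemes in $\overline{\mathcal Q}$. It suffices to prove Proposition 6.1 for one minimal scheme, and by Lemma 6.3 we may take it homogeneous. We fix such a scheme.

### 6.3 Minimal Schemes are Linear

**Lemma 6.4.** *Every saturated piece $G$ is linear.*

**Proof.** Let $B$ be the manifold of positions of $G$, and $V(q,v)$ the tangent space to its fiber at $(q,v)$. Freeze $G$. By minimality, there is a piece of the limit scheme on which $(q,u)\mapsto\Psi(q,0,u)$ has rank $g$. Let $E$ be the image of its derivative. It does not depend on $v$.

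The tangent space to $\{(q,\varepsilon v)\}$ converges to $T_qB\oplus V(q,v)$. Therefore $d\Psi$ maps this space, together with the variations of $u$, onto a space of dimension at most $g$. That space contains $E$, so it equals $E$. By linearity the same is true of $T_qB\oplus\widehat V$, where $\widehat V$ is the sum of the spaces $V(q,v)$ over nearby $v$ in the fiber.

We claim that $d\Psi$ loses no dimension on this larger space. Each launch, with the flight that follows, adds $d+1$ dimensions, and each arrival removes at most $d+1$. Reflections on the anchor are invertible. At a burst, the identity $\delta q^+=R\,\delta q^-$ holds on each summand by passing to the limit in (2), and so it holds on the sum. If $\delta q^-=0$, the definition of $\Psi$ gives $\delta v^+=R\,\delta v^-$. So bursts act injectively.

Thus $\dim B+\dim\widehat V\le g=\dim G$, and $V(q,v)=\widehat V$. The fibers are affine, and by homogeneity they are linear. ∎

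### 6.4 All Balls Become Free

Given a saturated piece, let $F$ consist of the two gate balls and the balls that are free in $G'$. Call the remaining balls the *core*. The piece is *settled* if the core is at rest. In that case $g-(m-1)=d(|F|-2)$, so $f=|F|$ is the same for all settled pieces.

**Lemma 6.5.** *Every saturated piece is followed by a settled one.*

**Proof.** Suppose the core moves. It suffices to reach a piece with larger $F$.

Keep one gate ball as anchor and call the other the *probe*. Let the remaining balls of $F$ move by themselves, with specular reflection on the wall and on these two balls held fixed. Almost every such trajectory is regular for all time, and we choose one that is. Using (M1) and (M2), and nearly specular launches, we can follow it as closely as we wish for any finite time. We make the probe land between any two consecutive instants with events. The balls of $F$ other than the anchor stay free until one of them meets the core.

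By Lemma 5.1(a), within bounded time and after boundedly many events of the core, some core ball does one of three things.

- It arrives at the wall. Then it is free, by the description following (3).
- It collides with a ball of $F$ other than the probe and the anchor.
- It is about to touch the probe. The probe's position is independent of the core, and a line meets $\partial_\sigma\Lambda$ at most twice. So by (G2) we can generically tap a core ball just before that moment.

In the last two cases we get a move consisting of a sheet, a burst in which a free ball hits a core ball, and another sheet. Both sheets have position rank $m$. Both are next to gates, so they are linear by Lemma 6.4. By Lemma 5.3 the core ball is free. In every case $F$ grows. ∎

**Lemma 6.6.** *After a settled piece, generically no ball of $F$ ever collides with the core.*

**Proof.** On the tangent space of a sheet, restrict $Q$ to the vectors that fix the anchor, and consider its positive index. This index does not decrease during a move. By (3) it is unchanged at gates, where it equals $d$ plus the index on $TG'$.

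After a settled piece, and until the core is hit, the index is $d(f-1)$. The displacements of the core lie in the kernel of $Q$.

Suppose that on some piece a ball of $F$ first hits a core ball $j$. By Lemma 5.3, $j$ is position-free. A displacement of $j$ alone, perpendicular to the line of centers, is thus a tangent vector in the kernel of $Q$. By (2) the collision makes $Q$ positive on it, so the index exceeds $d(f-1)$ from then on. This is impossible at the later settled piece given by Lemma 6.5. ∎

**Proof of Proposition 6.1.** Take a settled piece and suppose $f<N$. Fix a generic position of the core. The balls of $F$ fill an open set of gates of the $f$-ball gas. Their component contains the projection of $\mathcal Q$, so it satisfies B).

By B), this component contains configurations in which a ball of $F$ overlaps a core ball. Dilating about that ball of $F$ brings another one to the wall, to serve as anchor. Almost every anchored state lies on a regular move, as one sees by running it backwards. So an open set of moves of the $f$-ball gas runs into the core.

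By Proposition 6.2 for $f$ balls, such moves are reached from our piece. This contradicts Lemma 6.6. Hence $f=N$, and the piece is open. ∎

### 6.5 Transitivity

**Proof of Proposition 6.2.** Let $\varphi$ be the indicator of the set of gates reached, which is open. Choose anchors by a fair coin and launch at unit temperature. This chain preserves the finite Gibbs measure on gates, because billiard maps preserve flux. Since $\varphi$ does not decrease along moves, it is almost everywhere invariant under them.

*The function $\varphi$ does not depend on the velocities.* Start from any small open set of frozen gates, so that $m=Nd-1$. By Property 6.1 and Remark 5.1, applied inductively, generic moves are regular and form a scheme. Proposition 6.1 now gives an open dense set $\mathcal U$ of gate positions at which some regular sequence of moves makes $(q,u)\mapsto\Psi(q,0,u)$ a submersion.

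Given $v$ and $v'$, there are then local diffeomorphisms $(q,u)\mapsto(q_\varepsilon,u_\varepsilon)$, tending to the identity in $C^1$, such that
$$\Psi(q,\varepsilon v,u)=\Psi(q_\varepsilon,\varepsilon v',u_\varepsilon).$$
After rescaling, this gives $\varphi(q,v)=\varphi(q_\varepsilon,v')$ almost everywhere. Letting $\varepsilon\to0$ in $L^1_{\rm loc}$, we find $\varphi=\varphi(q)$ almost everywhere over $\mathcal U$.

*It is locally constant.* Let $W_i$ be the set of configurations in $\overline{\mathcal Q}$ with no ball–ball contact and at least $i$ balls on the wall. Take two gate positions $q,q'$ near a point of $W_2$ whose gate pairs have a ball in common. We can pass from $q$ to $q'$ without collisions, sliding the common balls and sending the others straight to their targets. The map from initial data and launches to $(q,q')$ is a submersion. So $\varphi(q)=\varphi(q')$ for almost all such $q,q'\in\mathcal U$. Disjoint gate pairs are linked through a third pair. Thus $\varphi$ defines a locally constant function on $W_2$.

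*The set $W_2$ is connected.* Translate each configuration of the connected set $W_0$ as far as possible in a fixed direction. By strict convexity this is a continuous map into $W_1$. Each point of $W_1$ is joined to its image within $W_1$, because its admissible translations form a point or a convex body, whose boundary is connected. So $W_1$ is connected. Maximal dilation about a ball on the wall is a continuous retraction of $W_1$ onto $W_2$.

Hence $\varphi$ is almost everywhere constant over $\mathcal U$. It equals $1$ on an open set, so the constant is $1$. ∎

## 7. Invariant Families Have Interior

Fix an invariant family $Y$. Let $m$ be the largest dimension of the sets of positions of the $Y_n$, and put $p=m-d+1$. Call a family of paths made of steps in $Y$ *full* if it carries a front of dimension $m+1$.

By Lemma 5.2, launching from a frozen subset of $Y$ of dimension $m$ gives a full family, and fullness persists. At a wall event that follows a flight, the positions of a full family have dimension $m$.

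### 7.1 Clearing the Wall

**Lemma 7.1.** *Consider a wall event of a full family, or a frozen subset of $Y$ of dimension $m$. From it one can reach wall states in $Y$, with positions of dimension $m$, whose marked ball is isolated. The only other balls on the wall in these states are balls that have rested there throughout.*

**Proof.** Work on a small piece. By A), take $X$ with $X\cdot n_\alpha\ge1$ for all active constraints. We may assume that its tangential part $X_\tau$ is nonzero at each ball on the wall.

Fix a small $\delta$ and use the following rule. If the erased velocity has tangential part $w_\tau$, launch within $\delta^4$ of $w'+\delta^3\nu$, where
$$w'=w_\tau\quad\text{if }|w_\tau|\ge\delta,\qquad w'=w_\tau+2\delta\,X_\tau/|X_\tau|\quad\text{otherwise}.$$
Collisions increase $X\cdot v$ and preserve $|v|$. Each launch satisfies
$$\Delta(X\cdot v)\ge\delta^3/2,\qquad\Delta|v|^2\le C\delta\,(1+|v|)\,\Delta(X\cdot v).$$
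Summing shows that $|v|$ stays bounded uniformly in small $\delta$. So there are only $O(\delta^{-3})$ launches at this instant.

By (G1), a ball receives total impulse $O(\delta^3)$ after its last launch, or else it would need another. It therefore leaves with normal speed $O(\delta^3)$ and tangential speed at least $\delta/2$. Hence a wall event occurs within time $O(\delta)$, before any new constraint becomes active.

If a non-isolated ball was launched, at least one contact has opened. Indeed, after the last such launch either a final collision separates its pair, or the launched ball generically separates from its neighbors.

Repeat the procedure with smaller $\delta$. Only finitely many rounds can open a contact or launch a resting ball. So eventually all launched balls are isolated, and generically one of them lands first and alone. ∎

Let $r$ be the least number of unmarked balls on the wall, among pieces of $Y$ with positions of dimension $m$. Lemma 7.1 has the following consequence.

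**Property 7.1.** *In a full family with only $r$ balls resting on the wall, generically none of them has a wall event. In particular, none of them is hit.*

All families below are of this kind. Their steps are therefore forced to carry out (M1)–(M4) as described. The limits of these maneuvers lie in $Y$, since each $Y_n$ is closed.

Sliding an isolated marked ball shows that the positions of the other balls have dimension at most $p$. By Lemma 7.1, $Y$ contains a frozen set $P'\times U$, where $\dim P'=p$, the isolated marked ball $b$ ranges over $U$, and $r$ other balls lie on the wall.

**Lemma 7.2.** *If $b$ taps a ball $j$ starting from such a set, then generically $j$ touches no third ball and is position-free in $P'$.*

**Proof.** After a preliminary chord, $b$ is free. Let $n$ be the line of centers and $u$ the velocity of $b$. The burst leaves the component $u^\perp$ orthogonal to $n$ unchanged. It gives the other balls the velocity $(u\cdot n)\omega$, where on a piece $\omega$ depends only on the positions. So $b$ generically separates from $j$ and lands isolated.

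The positions of the other balls at landing thus form a set of dimension at most $p$. This set accumulates on an open part of $P'$ as the point of impact approaches the wall. Near a generic point of $P'$ it is therefore contained in $P'$.

With the positions and $u\cdot n$ fixed, the landing time varies with $u^\perp$, since the wall contains no piece of a hyperplane. Hence the other balls stay in $P'$ for an interval of times. The sheet after the burst then has position rank at most $p+d$, and Lemma 5.3 applies. ∎

### 7.2 Building a Scheme

Regard a wall state as a state of the anchored gas, with the marked ball $b$ as anchor. Call an anchored sheet with $v\neq0$ *watched* if:

- it starts in $Y$, with $b$ isolated and $r$ other balls resting on the wall;
- the position of $b$ has rank $d-1$;
- it carries a front of dimension $p$ fixing $b$.

Launching $b$ from a watched sheet gives a full family.

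**Lemma 7.3.** *Generically a watched sheet stays in $Y$ until an event of one of the three kinds allowed in a simple move. After a burst or a reflection it continues in $Y$. After an arrival, every move from the resulting gate starts in $Y$.*

**Proof.** Let $\tau$ be the first time at which straight motion must stop or some ball touches $b$. By (M1), all states up to time $\tau$ are in $Y$. Their positions fill a manifold $P'\times U$ with $\dim P'=p$. The positions at time $\tau$ have dimension at least $m-1$.

*Case 1: some ball touches $b$.* Such a ball $j$ is moving, so the condition $q_j\in\partial_\sigma\Lambda$ defines a proper subset of $P'$. The positions with $q_j=q_b+\sigma\nu$ thus have dimension at most $p-1<m-1$. By (G2), the spheres about the touching balls are therefore generically transversal to the wall.

Freeze just before $\tau$ and tap one of these balls, say $j$. By Lemma 7.2 it is position-free and has no permanent contact. By Remark 5.1, its contact with $b$ is generically transversal and coincides with no other event. Now (M2) realizes the reflection.

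*Case 2: $b$ is untouched and no moving ball is on the wall.* Launch $b$ at time $\tau$ along a very short chord. By Property 7.1, the step consists of a burst among balls off the wall, followed by the landing of $b$. In the limit, $Y$ contains the outcome of a burst.

*Case 3: $b$ is untouched and a moving ball is on the wall.* Launch $b$ as in Case 2, and answer the wall events at time $\tau$ by the rule of Lemma 7.1. The landing time of $b$ is a free small parameter. So during the next flight the other balls have position rank at most $p$.

Let $E$ be the span of the normals of their constraints active at $\tau$, and $\Pi$ the orthogonal projection onto $E$. Their positions at time $\tau$ form a manifold of dimension $p-1$ orthogonal to $E$. The rank bound therefore forces $\Pi v^+$ and its derivatives in the launch velocities to be collinear, where $v^+$ is the outgoing velocity.

Let $\ell$ be the last non-isolated ball launched, or any launched ball if all are isolated. Launches of isolated balls commute with all other events. So $v^+=R(v_0+u^{(\ell)})$, where $u$ is the last launch velocity of $\ell$, the vector $v_0$ has zero $\ell$-th component, and the product of reflections $R$ commutes with $\Pi$. Collinearity now gives
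$$v_0+u_\tau^{(\ell)}\perp E\quad\text{for an open set of tangential parts }u_\tau .\tag{4}$$

Suppose $\ell$ touches a ball $j$. By (4), $j$ lies in the direction $\nu$ from $\ell$, and this is the only approaching pair. Its collision removes all the normal velocity of $\ell$. By (G1), $\ell$ must be launched again, a contradiction.

So all launched balls are isolated, and we may take $R$ to be the identity. Then (4) says that no other constraint opens, so nothing else happens at time $\tau$. Finally, (M3) starts either move in $Y$. ∎

**Proof of Theorem 2.** We first find a watched sheet. Start from the frozen set $P'\times U$. Turn a chord issuing from $q_b$ away from the tangent direction and towards another center, until it first meets a sphere of radius $\sigma$ about some center.

Suppose the far end of this chord lies on such a sphere. That sphere is not inscribed, since otherwise an earlier chord would have met it. So we can tap a ball there. By Lemma 7.2 it is set in motion, and $b$ lands isolated.

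Otherwise the chord only grazes. Launch $b$ along a nearby chord that cuts a sphere. By compactness of steps and Property 7.1, the step ends with $b$ landing isolated. Some other ball is then moving. If not, conservation of momentum would give $b$ its launch velocity $u$ again, and the growth of $q\cdot v$ would give
$$(q_b(t)-q_b(0))\cdot u>t|u|^2.$$
This is impossible, because the speed of $b$ never exceeds $|u|$.

In both cases, one more short chord and Lemma 5.2 give a watched sheet. By Lemmas 7.3 and 5.1(a) it leads to a family of gates. Freeze this family and slide both gate balls. We obtain frozen gates $C\times U\times U'$ from which every move starts in $Y$. The front gives $\dim C\ge p-d$, and the definition of $m$ gives equality.

Lemma 7.3 and the argument for Property 6.1 now continue all generic moves within $Y$, through watched sheets. They form a scheme. By Proposition 6.1 it reaches an open set of gates, and the next sheet is an open subset of $Y$. ∎

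## 8. The Stationary State and Time Averages

Let $\Sigma_0$ be the set of wall states from which almost surely all steps are regular. Let $\mathcal P$ be the transition kernel on $\Sigma_0$ from one wall hit to the next, and put $H=|v|^2$.

### 8.1 Uniform Accessibility

**Lemma 8.1.** *Any nonempty open set of wall states leads to any other by a regular path.*

**Proof.** Let $Z$ be the closure of the set of states reached from the first open set. By continuity, $Z$ is invariant under regular steps. By (M1)–(M3) it is then invariant under generic regular anchored motion. Such motion leads from the first set to an open set of gates. By Proposition 6.2, $Z$ contains the moves from a dense set of gates. Almost every wall state lies on a regular move, so $Z$ is everything. ∎

We use the following known fact. *If $\Phi(x,u)$ is semi-algebraic and $(\Phi(x_i,u))_i$ is bounded for each $u$, then a subsequence converges for every $u$, and the limit is semi-algebraic.* The subsequence comes from Rosenthal's theorem [R], since semi-algebraic families have finite VC dimension. The limit is semi-algebraic by [MS]; see [vdD].

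**Lemma 8.2.** *For every nonempty open set $U$ of wall states and every $H_*$,*
$$\inf\Big\{\sum_{n\ge1}2^{-n}\mathcal P^n(x,U):\ x\in\Sigma_0,\ H(x)\le H_*\Big\}>0.$$
*Moreover, from each $x\in\Sigma_0$ there is a regular path along which the map from launch velocities to the final state is a submersion.*

**Proof.** Encode a launch by $u\in\mathbb R^d$, using whichever of $\pm u$ points inwards. Let $\Phi_n(x,u_1,\dots,u_n)$ be the state after $n$ regular steps, extended by a constant where it is undefined.

Take any sequence $x_i\in\Sigma_0$ of bounded energy. Along a subsequence, each $\Phi_n(x_i,\cdot)$ converges to a semi-algebraic map $\phi_n$. For generic launches, $\phi_n$ and $\phi_{n+1}$ are joined by a step.

Let $Z_n$ be the closure of the union, over $j\le n$, of the images under $\phi_j$ of the open dense sets where they are continuous. By compactness of steps, every launch from $Z_n$ has a step ending in $Z_{n+1}$.

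Let $Y_n$ consist of the limits of $(k,q_i,\varepsilon_iv_i)$, where $(k,q_i,v_i)\in Z_n$ and $\varepsilon_i\to0$. These sets form an invariant family. Also $\dim Y_n\le\dim Z_n$, since $Y_n\times\{0\}$ lies in the frontier of the set $\{(k,q,\varepsilon v,\varepsilon):(k,q,v)\in Z_n,\ \varepsilon>0\}$. By Theorem 2, some $\phi_j$ has full rank on an open set. For a constant sequence this is the second assertion.

By Lemma 8.1, the states having a regular path to $U$ form an open dense set. So $\phi_j$ maps an open set of launches into it. The launch densities are locally bounded below on inward velocities, uniformly in the wall point. Fatou's lemma gives $\liminf_i\mathcal P^n(x_i,U)>0$ along the subsequence, for some $n$. Since the sequence was arbitrary, the first assertion follows. ∎

The submersion provides open sets $U,O$ and an integer $n$ such that $\mathcal P^n(x,\cdot)\ge c\,\mathrm{Leb}|_O$ for $x\in U$. Hence every set $\{H\le H_*\}$ is *petite*: on it, $\sum2^{-n}\mathcal P^n(x,\cdot)$ dominates a fixed nonzero measure.

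### 8.2 Recurrence

**Proposition 8.3.** *The chain $\mathcal P$ is positive Harris recurrent.*

**Proof.** Let $u_j$ and $a_j$ be the launch velocity and the arrival speed of the $j$-th step. Then
$$H_n=H_0+\sum_{j\le n}\big(|u_j|^2-a_j^2\big),\qquad\mathbb E|u_j|^2\le C_0.$$
After an arrival of speed at most $K$, the next launch is elastic with probability at least some $\theta(K)>0$. Put $K_0=0$, and choose $K_j$ inductively so that
$$2^{-j}K_j^2\prod_{i<j}\theta(K_i)\ge(C_0+1)j .$$
Take $n_0$ and $H_*$ from Lemma 5.1(b), and let $H(x)>H_*$.

Condition each launch in turn to be elastic. Under this law, some $j=j(x)\le n_0$ has probability at least $2^{-j}$ of being the first index with $a_j>K_j$. Under the true law, $a_j>K_j$ thus has probability at least $2^{-j}\prod_{i<j}\theta(K_i)$. Therefore
$$\mathbb E_xH_{j(x)}\le H(x)-j(x).$$
By optional stopping, the mean number of steps needed to reach $\{H\le H_*\}$ is at most $H(x)$.

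Since $\mathcal PH\le H+C_0$, the mean return time to this petite set is bounded on it. A chain that almost surely reaches such a set from every point is positive Harris recurrent [MT, Chapters 9–11]. ∎

### 8.3 Continuous Time

**Proof of Theorem 1.** Let $\pi$ be the invariant probability of $\mathcal P$. By Lemma 5.1(a), a step launched with velocity $u$ lasts at most $C/|u|$. So the mean duration of a step is uniformly bounded.

Define $\mu$ as the expected occupation measure of one step started from $\pi$, normalized to be a probability. The law of large numbers for positive Harris chains gives item 1, because durations are positive, and it also gives item 2. The measure $\mu$ is stationary.

The chain at constant temperature has transition measures equivalent to those of $\mathcal P$, and it preserves the Gibbs measure on wall states. Invariant probabilities of Harris chains with equivalent transition measures are equivalent. Hence $\mu$ is equivalent to the Gibbs state, and so to Lebesgue measure.

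For item 3 we must also randomize the elapsed time. Shrink $U$ and $O$ so that each point of $U$ can be steered to each point of $O$, by launches depending smoothly on both. By Lemma 8.1 there is a regular path from some $y\in O$ to some $x\in U$. Steering back gives a regular loop at $y$, of duration $t_0>0$.

For $s$ near $1$, write $sy$ for the state $y$ with velocities multiplied by $s$. Starting in $U$:

1. steer to $sy$;
2. run the rescaled loop $M$ times;
3. follow the rescaled path to $sx$;
4. steer to an arbitrary point of $O$.

The total time is $Mt_0/s$ plus a smooth function independent of $M$. For large $M$, the map from launch velocities to the pair (final state, total time) is therefore a submersion.

So, uniformly over an open set of initial states, the law of this pair dominates a product of restricted Lebesgue measures. Splitting at visits to this set makes $x(t)$ a regenerative process, whose cycle length is absolutely continuous and has finite mean. Such a process converges in total variation to its stationary law [As, Corollary VI.1.4]. ∎

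## 9. Some Questions

1. Can hypothesis B) be removed? It is what prevents a resting ball from staying out of reach of the others. Sparse jammed packings [K] suggest that on other components no uniform minorization holds.
2. Does Theorem 1 hold in a rectangular box? Our maneuvers rely on the curvature of the wall.
3. What is the rate of convergence to $\mu$? Slow balls should make it polynomial.
4. The proof gives no information on the dependence on $N$, and so says nothing about Fourier's law. Does the heat current under $\mu$ have the predicted size as $N\to\infty$ at fixed volume fraction?
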